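\documentclass[oneside]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{hyperref}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Det}{\mathbf{det}}
\newcommand{\Pf}{\mathbf{pf}}
\newcommand{\cS}{\mathcal{S}}

\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\let\wr\relax
\DeclareMathOperator{\wr}{wr}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{The $n\times n$ Determinant Has Product Rank $2^{O(n\log\log n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the product rank and the tensor rank of the $n\times n$ determinant $\Det_n$ are at most
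$2^{O(n\log\log n)}$ over every field. In characteristic zero, where the bounds in the literature are all of the form
$n^{(1-o(1))n}$, the same estimate holds for the Waring ranks of the determinant and the Pfaffian.
Over infinite fields of characteristic $p$ with $0<p\leq 4n$, we prove that the product rank and the tensor rank of $\Det_n$ are
$2^{\Theta(n)}$, with constants independent of $p$.
\end{abstract}
\maketitle

\section*{Introduction}

Let $(x_{ij})$ be an $n\times n$ matrix of indeterminates. Its determinant
\[
  \Det_n=\sum_{\sigma\in S_n}\sgn(\sigma)\,x_{1\sigma(1)}\dotsm x_{n\sigma(n)}
\]
comes to us as a sum of $n!$ products of linear forms. How many such products are really needed?
If the signs are dropped, the identities of Ryser \cite{Ryser} and Glynn \cite{Glynn} for the permanent
bring the number down to $2^n-1$ and $2^{n-1}$.

The signs have proved to be a serious obstacle.
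Derksen \cite{Derksen} wrote $\Det_3$ with $5$ products, and hence $\Det_n$ with $(5/6)^{\lfloor n/3\rfloor}n!$ products.
Ilten and Teitler \cite{IT} proved that $5$ is optimal.
Houston, Goucher, and Johnston \cite{HGJ} found a formula whose length is the Bell number $B_n$,
and Ju, Choi, and Kim \cite{JCK} recently shortened it to $B_n-2^{n-1}+n+1$.
Like $n!$ itself, each of these numbers is $n^{(1-o(1))n}$.
The known lower bounds, which go back to Nisan and Wigderson \cite{NW}, are only $2^{\Omega(n)}$.

We will show that the lower bounds are nearly right. There is an identity
\begin{equation}\label{eq:main}
  \Det_n=\sum_{\pi}\lambda(\pi)\prod_{i=1}^n\Bigg(\sum_{j\,:\ i\text{ precedes }n+j\text{ in }\pi}x_{ij}\Bigg),
\end{equation}
in which $\pi$ runs over the orderings of $\{1,\dotsc,2n\}$, the $\lambda(\pi)$ are integers, and at most
\[
  \big(13\lceil\log_2(2n+1)\rceil\big)^{2n}=2^{O(n\log\log n)}
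\]
of them are nonzero. The same integers give short expressions for the determinant and the Pfaffian in terms of powers of linear forms.

In positive characteristic we can go further. The formula of \cite{HGJ} shrinks to roughly $p^n$ terms in a fixed characteristic $p$,
but it does not shrink at all once $p>n/2$.
We will show that over infinite fields $C^n$ terms suffice, with one absolute constant $C$, for all primes $p\leq 4n$.
This is optimal up to the value of $C$. We do not know whether the factor $\log\log n$ can also be removed in characteristic zero.

Both proofs use a cohomology class of degree two whose $n$th power is nonzero.
For \eqref{eq:main} it is the Chern class of the Hopf bundle over $\CP^n$; in characteristic $p$ it is a class of a cyclic group.
Cup products were related to the rank of $\Det_n$ by Avvakumov and Karasev \cite{AK}, who use classes of odd degree and obtain one term for each simplex of a triangulation.
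Our triangulation is enormous. The point is that the term attached to a simplex depends only on a cyclic order, and we can arrange for very few cyclic orders to occur.

\section{Product Rank}

\subsection{Definitions and known bounds}
Let $\KK$ be a field and $F$ a form of degree $d$ over $\KK$.
The \emph{product rank} $\pr(F)$ is the smallest number of products of $d$ linear forms having $F$ in their span.
Using only $d$th powers of linear forms defines the \emph{Waring rank} $\wr(F)$.
For the determinant, using only products whose $i$th factor involves just the $i$th row defines the \emph{tensor rank} $\tr(\Det_n)$.

The partial derivatives of order $j$ span a space of dimension $\binom nj^2$ for $\Det_n$, and of dimension at most $\binom nj$ for a product of $n$ linear forms.
So, as in \cite{NW}, over any field
\begin{equation}\label{eq:lower}
  \tr(\Det_n)\geq\pr(\Det_n)\geq\binom{n}{\lfloor n/2\rfloor}.
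\end{equation}
In characteristic zero, Han, Ju, and Kim \cite{HJK} have a stronger exponential lower bound for $\tr(\Det_n)$.

Up to a factor polynomial in $n$, the number $\pr(\Det_n)$ is the size of a smallest homogeneous $\Sigma\Pi\Sigma$-circuit for $\Det_n$.
Inhomogeneous circuits can be much smaller \cite{GKKS}, but their products have far more than $n$ factors.

\subsection{Cyclic orders and product rank}
Put $N=2n+1$ and $A=\{0,1,\dotsc,2n\}$. A \emph{cyclic order} on a finite set is a linear order considered up to rotation.
Given a cyclic order $\pi$ on $A$ and $o\in A$, let $\leq_o$ be the linear order in $\pi$ which starts at $o$.
Through $\leq_0$, cyclic orders on $A$ correspond to orderings of $\{1,\dotsc,2n\}$.
We write $[a\leq_o b]_\pi$ for $1$ if $a\leq_o b$ and for $0$ otherwise. For distinct $a,b,c$ we set
\[
  \gamma_\pi(a,b,c)=[c\leq_a b]_\pi .
\]

Call an integer-valued function $\lambda$ on the cyclic orders of $A$ a \emph{cycle} if, for every $a\in A$ and every cyclic order $\rho$ on $A\setminus\{a\}$,
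the sum of $\lambda(\pi)$ over all $\pi$ restricting to $\rho$ is zero. Its \emph{degree} is
\[
  \deg\lambda=\sum_\pi\lambda(\pi)\prod_{i=1}^n\gamma_\pi(2i-2,2i-1,2i).
\]
The sign of a sequence with a repeated entry is understood to be zero.

\begin{prop}\label{prop:sign}
Let $\lambda$ be a cycle. For all $a_1,\dotsc,a_{2n}\in\{1,\dotsc,2n\}$,
\[
  \sum_\pi\lambda(\pi)\prod_{i=1}^n[a_{2i-1}\leq_0a_{2i}]_\pi=(-1)^n\deg(\lambda)\,\sgn(a_1,\dotsc,a_{2n}).
\]
\end{prop}
\begin{proof}
Let $H\subset\ZZ^A$ consist of the vectors with coordinate sum zero. It has the basis $u_a=e_a-e_0$, $1\leq a\leq 2n$.
Realize a cyclic order $\pi$ by distinct points $t_a\in\RR/\ZZ$, and let $\theta_{ab}\in[0,1)$ represent $t_b-t_a$. Define a bilinear form on $H$ by
\[
  B_\pi(h,h')=-\sum_{a,b}\theta_{ab}h_ah'_b .
\]
For $a,b\neq o$ we have
\begin{equation}\label{eq:B1}
  B_\pi(e_a-e_o,e_b-e_o)=\theta_{ao}+\theta_{ob}-\theta_{ab}=[a\leq_ob]_\pi,
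\end{equation}
and for distinct $a,b,c$ we have
\begin{equation}\label{eq:B2}
  -B_\pi(e_b-e_a,e_c-e_b)=\theta_{ab}+\theta_{bc}-\theta_{ac}=\gamma_\pi(a,b,c).
\end{equation}
By \eqref{eq:B1}, the form $B_\pi$ depends only on $\pi$, and its restriction to $H_a=\{h\in H: h_a=0\}$ depends only on the restriction of $\pi$ to $A\setminus\{a\}$.
Since $\lambda$ is a cycle, the multilinear form
\[
  M(h_1,\dotsc,h_{2n})=\sum_\pi\lambda(\pi)\prod_{i=1}^nB_\pi(h_{2i-1},h_{2i})
\]
therefore vanishes whenever all of its arguments lie in the same $H_a$.

Taking $a\neq0$, we see that $M(u_{a_1},\dotsc,u_{a_{2n}})=0$ unless $(a_1,\dotsc,a_{2n})$ is a permutation.
Now fix such a permutation and two positions $i\neq j$. Put
\[
  h_i=h_j=u_{a_j}-u_{a_i},\qquad h_l=u_{a_l}-u_{a_i}\quad(l\neq i,j).
\]
These vectors lie in $H_0$, so $M(h_1,\dotsc,h_{2n})=0$. Expand by multilinearity.
A nonzero term uses every basis vector, and for $l\neq i,j$ the vector $u_{a_l}$ is available only in position $l$.
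Just two terms remain, and they say that exchanging $a_i$ and $a_j$ changes the sign of $M(u_{a_1},\dotsc,u_{a_{2n}})$.

Hence $M$ is a multiple of the determinant in the basis $u_1,\dotsc,u_{2n}$.
The vectors $e_1-e_0,\,e_2-e_1,\dotsc,e_{2n}-e_{2n-1}$ have determinant $1$ in this basis, so by \eqref{eq:B2} the multiple is $(-1)^n\deg\lambda$.
Now apply \eqref{eq:B1} with $o=0$.
\end{proof}

\section{The Determinant}

Let $\Pf_{2n}$ be the Pfaffian of a generic skew-symmetric $2n\times 2n$ matrix, and let $k=\lceil\log_2(2n+1)\rceil$.

\begin{thm}\label{thm:det}
There is an identity \eqref{eq:main} over $\ZZ$ with at most $(13k)^{2n}$ terms. In particular, over every field,
\[
  \pr(\Det_n)\leq\tr(\Det_n)\leq(13k)^{2n}.
\]
If $n!\neq0$ in $\KK$, then $\wr(\Det_n)$ and $\wr(\Pf_{2n})$ are also at most $(13k)^{2n}$.
\end{thm}

In view of Proposition \ref{prop:sign}, we are looking for a cycle of degree $\pm1$ with small support.
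We first describe the support, and then construct the cycle in three steps.

Split $A$ into two intervals whose sizes differ by at most one, and continue in the same way until only singletons are left.
The intervals with at least two elements which arise, including $A$, are the \emph{nodes}.
A node $I$ has a lower part $I'$ and an upper part $I''$.
There are $2n$ nodes, and each element of $A$ lies in at most $k$ of them.

Let $w$ be a cyclic word in which every letter of $A$ occurs at least once.
For a node $I$, erase the letters outside $I$. Going once around what remains, we change between $I'$ and $I''$ a positive even number of times, say $2r_I(w)$.
The \emph{excess} of $w$ is
\[
  \ex(w)=\sum_I\big(r_I(w)-1\big).
\]
Erasing letters, while keeping at least one copy of each, cannot increase the excess.
Up to normalization this statistic is Wilber's alternation bound for binary search trees \cite{Wilber}.
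The factor $\log\log n$ in the next estimate is the one familiar from Tango trees \cite{DHIP}.

\begin{prop}\label{prop:count}
At most $(13k)^{2n}$ cyclic orders on $A$ have excess at most $n$.
\end{prop}
\begin{proof}
Let $I$ be a node, and put $s'=|I'|$ and $s''=|I''|$. Fix cyclic orders on $I'$ and $I''$.
To extend them to a cyclic order on $I$ with $r_I=r$, we cut each into $r$ arcs and then interlace the arcs in one of $r$ ways. The number of choices is
\[
  r\binom{s'}{r}\binom{s''}{r}\leq s's''\binom{s'-1}{r-1}\binom{s''-1}{r-1}.
\]
For $t>0$, the sum of these numbers with weights $t^{2(r-1)}$ is at most $s's''(1+t)^{|I|-2}$. Working up from the singletons, we get
\[
  \sum_\pi t^{2\ex(\pi)}\leq\prod_I|I'|\,|I''|\,(1+t)^{|I|-2}.
\]
Here $\sum_I(|I|-2)\leq Nk-4n\leq2nk$.

Let $P(s)$ be the product of the numbers $|I'|\,|I''|$ when the splitting starts from an interval of size $s$.
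Then $P(1)=1$ and $P(s)=s's''P(s')P(s'')$. Since $s^2\leq\frac92s's''$, induction gives $P(s)\leq(9/2)^{s-1}/s^2$.
With $t=1/k$, the number of $\pi$ with $\ex(\pi)\leq n$ is thus at most
\[
  k^{2n}\,(9/2)^{2n}\,(1+1/k)^{2nk}\leq(9ek/2)^{2n}\leq(13k)^{2n}.\qedhere
\]
\end{proof}

Next we make cyclic words into a space. Let $\TT=\RR/\ZZ$, with Lebesgue measure $\mu$.
Consider step functions $f:\TT\to A$, constant on each of finitely many half-open arcs, which take every value on a set of measure $1/N$.
The successive values of $f$ form a cyclic word, so $r_I(f)$ and $\ex(f)$ are defined.
Let $\cS_m$ be the set of such functions with $\ex(f)\leq m$, with the metric $d(f,g)=\mu\{f\neq g\}$.

A jump of $f$ between the values $a$ and $b$ is counted as a change at the smallest node containing both. So
\begin{equation}\label{eq:jumps}
  \text{every $f\in\cS_m$ has at most $2(m+2n)$ jumps.}
\end{equation}
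The group $\TT$ acts continuously on $\cS_m$ by $(\tau\cdot f)(t)=f(t+\tau)$.

\begin{prop}\label{prop:sort}
The inclusion $\cS_m\to\cS_{m+1}$ is homotopic to a constant map.
\end{prop}
\begin{proof}
Identify $\TT$ with $[0,1)$. We sort $f$ one node at a time, treating every node before the nodes contained in it.
For an interval $I\subseteq A$ put
\[
  J_I=\big[\tfrac1N\min I,\ \tfrac1N(1+\max I)\big).
\]
When the turn of $I$ comes, the current function $f$ will lie in $\cS_m$ and satisfy $f^{-1}(I)=J_I$. This is true at the start, when $I=A$.

Write $J_I=[\alpha,\beta)$. For $s\in[\alpha,\beta]$, rearrange $[\alpha,s)$ so that the points with values in $I'$ come first and those with values in $I''$ come second,
keeping the order within each group. That is, put $f^s=f\circ\varphi_{f,s}^{-1}$, where
\[
  \varphi_{f,s}(t)=\begin{cases}
    \alpha+\mu\big([\alpha,t)\cap f^{-1}(I')\big)&\text{if $t\in[\alpha,s)$ and $f(t)\in I'$,}\\
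    s-\mu\big([t,s)\cap f^{-1}(I'')\big)&\text{if $t\in[\alpha,s)$ and $f(t)\in I''$,}\\
    t&\text{otherwise.}
  \end{cases}
\]
This is a measure-preserving bijection of $[0,1)$, and $f^\alpha=f$.

The function $f^s$ depends continuously on $(f,s)$. Indeed, suppose $d(f,g)+|s-s'|\leq\epsilon$.
For $t$ outside a set of measure $\epsilon$ we have $f(t)=g(t)$ and $|\varphi_{f,s}(t)-\varphi_{g,s'}(t)|\leq2\epsilon$.
So for $u$ outside a set of measure $\epsilon$, the value $g^{s'}(u)$ is taken by $f^s$ within distance $2\epsilon$ of $u$.
If $f^s$ has $q$ jumps, it follows that $d(f^s,g^{s'})\leq(1+4q)\epsilon$.

We now follow the excess. Let $I_1\neq I$ be a node.
If $I_1\subset I$, then $\varphi_{f,s}$ is increasing on $f^{-1}(I_1)$.
If $I_1$ contains $I$ or is disjoint from it, then the preimages of $I_1'$ and $I_1''$ do not move.
In all cases $r_{I_1}(f^s)=r_{I_1}(f)$.

At the node $I$, suppose first that $s<\beta$.
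We pass from the word of $f$ to that of $f^s$ by erasing a segment and inserting a segment with at most one change between $I'$ and $I''$.
Erasing does not increase the number of changes, and inserting adds at most three.
As this number is even, $r_I(f^s)\leq r_I(f)+1$. So $f^s\in\cS_{m+1}$.
For $s=\beta$ we have $r_I(f^\beta)=1$, so $f^\beta$ is back in $\cS_m$.

The preimages of $I'$ and $I''$ under $f^\beta$ are $J_{I'}$ and $J_{I''}$, and nothing outside $J_I$ has changed. We may therefore go on to the next node.
After the last node, every function has become $t\mapsto\lfloor Nt\rfloor$.
\end{proof}

Let $\tau\in\TT$ act on the unit sphere $S^{2m+1}\subset\CC^{m+1}$ as multiplication by $e^{2\pi i\tau}$.
Each orbit is an oriented circle, so distinct points on it have a cyclic order.

\begin{prop}\label{prop:open}
There are pairwise disjoint open sets $O_a\subset S^{2n+1}$, $a\in A$, each meeting every orbit, with the following property.
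Whenever points $y_a\in O_a$, $a\in A$, lie on one orbit, their cyclic order has excess at most $n$.
\end{prop}
\begin{proof}
We build continuous equivariant maps $F_m:S^{2m+1}\to\cS_m$ by the induction customary in Borsuk--Ulam arguments; compare \cite{Matousek}.
For $F_0$ take the orbit of $t\mapsto\lfloor Nt\rfloor$.
Given $F_m$, Proposition \ref{prop:sort} extends it to a continuous map $E:D\to\cS_{m+1}$ on the closed unit ball $D\subset\CC^{m+1}$. Set
\[
  F_{m+1}\Big(\tau\cdot\big(z,\sqrt{1-|z|^2}\big)\Big)=\tau\cdot E(z).
\]
The parametrization $\TT\times D\to S^{2m+3}$ on the left is a quotient map. It identifies points only where $|z|=1$, and there the right side equals $F_m(\tau\cdot z)$.
So $F_{m+1}$ is well defined, continuous, and equivariant.

Write $f_y=F_n(y)$ and $\delta=1/(12nN)$, and define the open sets
\[
  O_a=\Big\{y\in S^{2n+1}:\ \mu\{t\in(-\delta,\delta): f_y(t)\neq a\}<\delta/2\Big\}.
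\]
Thus $\tau\cdot y\in O_a$ means that $f_y=a$ on $(\tau-\delta,\tau+\delta)$, except on a set of measure less than $\delta/2$.
By \eqref{eq:jumps}, $f_y$ equals $a$ on some arc of length $1/(6nN)=2\delta$. Hence $O_a$ meets every orbit.

Suppose that $\tau_a\cdot y\in O_a$ and $\tau_b\cdot y\in O_b$ with $a\neq b$.
The arcs of radius $\delta$ about $\tau_a$ and $\tau_b$ overlap in measure less than $\delta$, since each common point is exceptional for one of them.
So $\tau_a$ and $\tau_b$ are more than $\delta$ apart. In particular $O_a\cap O_b=\emptyset$.

Finally, suppose that $\tau_a\cdot y\in O_a$ for all $a$. The arcs of radius $\delta/2$ about the $\tau_a$ are disjoint, and $f_y$ takes the value $a$ somewhere on the $a$th arc.
The cyclic order of the $\tau_a$ is therefore obtained from the word of $f_y$ by erasing letters, and its excess is at most $n$.
\end{proof}

The last step uses the fact that $\gamma$ represents the first Chern class. This description appears in Mn\"ev \cite{Mnev};
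see also Mn\"ev and Sharygin \cite{MS} for the relation between powers of the Chern class and parities of cyclic words.

\begin{prop}\label{prop:cycle}
There is a cycle of degree $\pm1$ supported on cyclic orders of excess at most $n$.
\end{prop}
\begin{proof}
Take the sets $O_a$ of Proposition \ref{prop:open}.
Every point of $\CP^n$ has a neighborhood over which the Hopf bundle $S^{2n+1}\to\CP^n$ has, for each $a$, a continuous section with values in $O_a$.
Triangulate $\CP^n$ so finely that the open star of each vertex lies in such a neighborhood, and subdivide barycentrically once more.
Label each vertex by the dimension of the simplex of which it is the barycenter.
Then every $2n$-simplex has exactly one vertex with each label in $A$. We order the vertices of every simplex by their labels.

For a vertex $v$ with label $a$, choose a section $\sigma_v$ over the open star of $v$ with values in $O_a$.
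The open stars of the vertices of a simplex $\Delta$ have a nonempty connected intersection.
Over it no two of the corresponding sections meet, so their cyclic order is constant.
This defines a cyclic order $\pi_\Delta$ on the labels of $\Delta$, compatible with passing to faces.
If $\dim\Delta=2n$, then $\ex(\pi_\Delta)\leq n$.

Write the fundamental cycle of $\CP^n$ as $\sum_\Delta\epsilon_\Delta\Delta$ with $\epsilon_\Delta=\pm1$, and put
\[
  \lambda(\pi)=\sum_{\Delta\,:\ \pi_\Delta=\pi}\epsilon_\Delta .
\]
A $(2n-1)$-simplex missing the label $a$ lies in exactly two $2n$-simplices, and it occurs in both boundaries with the sign $(-1)^a$.
These two simplices therefore have opposite coefficients $\epsilon_\Delta$, while their cyclic orders agree on $A\setminus\{a\}$.
For each $a$ this pairs off all the $2n$-simplices. So $\lambda$ is a cycle.

To find its degree, write $\sigma_v=\theta_{uv}\cdot\sigma_u$ for adjacent vertices $u<v$, with $\theta_{uv}$ continuous and taking values in $(0,1)$.
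The $\theta_{uv}$ are real lifts of the transition functions of the Hopf bundle for the cover by open stars.
Hence the integer cocycle $\theta_{uv}+\theta_{vw}-\theta_{uw}$ represents, up to sign, the first Chern class, which generates the ring $H^*(\CP^n,\ZZ)$.
By the second equality in \eqref{eq:B2}, its value on a triangle of $\Delta$ with labels $a<b<c$ is $\gamma_{\pi_\Delta}(a,b,c)$.
Evaluating its $n$th cup power on the fundamental cycle gives
\[
  \pm1=\sum_\Delta\epsilon_\Delta\prod_{i=1}^n\gamma_{\pi_\Delta}(2i-2,2i-1,2i)=\deg\lambda.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
Take $\lambda$ from Proposition \ref{prop:cycle}, with its sign chosen so that $\deg\lambda=(-1)^n$.
By Proposition \ref{prop:count} it has at most $(13k)^{2n}$ nonzero values. Put
\[
  l_{\pi,i}=\sum_{j=1}^n[i\leq_0n+j]_\pi\,x_{ij}.
\]
By Proposition \ref{prop:sign}, the coefficient of $x_{1j_1}\dotsm x_{nj_n}$ in $\sum_\pi\lambda(\pi)\,l_{\pi,1}\dotsm l_{\pi,n}$ is
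\[
  \sgn(1,n+j_1,2,n+j_2,\dotsc,n,n+j_n)=(-1)^{\binom n2}\sgn(j_1,\dotsc,j_n).
\]
After multiplying by $(-1)^{\binom n2}$, this is \eqref{eq:main}.

Now let $z_{ab}$, $1\leq a<b\leq2n$, be the variables of the Pfaffian. Expanding the powers and using Proposition \ref{prop:sign} again gives
\[
  \sum_\pi\lambda(\pi)\Big(\sum_{a<b}[a\leq_0b]_\pi\,z_{ab}\Big)^n=n!\,\Pf_{2n},
\]
since each perfect matching arises from $n!$ orderings of its pairs, all with the same sign. This bounds $\wr(\Pf_{2n})$.
Setting $z_{i,n+j}=x_{ij}$ and all other variables to zero turns $\Pf_{2n}$ into $\pm\Det_n$, so the same bound holds for $\wr(\Det_n)$.
\end{proof}

\begin{rem}
Together with \eqref{eq:lower}, the theorem determines $\log\pr(\Det_n)$ and $\log\tr(\Det_n)$ up to a factor $O(\log\log n)$ over every field.
The gain is asymptotic: for small $n$ the formulas of \cite{HGJ,JCK} are much shorter.
\end{rem}

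\begin{rem}
The identity \eqref{eq:main} relies on heavy cancellation. For fixed $\pi$, the rows of the matrix $([i\leq_0n+j]_\pi)$ are indicator vectors of nested sets, so its determinant is $0$ or $\pm1$.
Applying $\det(\partial/\partial x_{ij})$ to both sides of \eqref{eq:main} then shows that $\sum_\pi|\lambda(\pi)|\geq n!$.
\end{rem}

\section{Positive Characteristic}

In characteristic $p$, a finite cyclic group can take over the role of the circle.

\begin{thm}\label{thm:charp}
Let $\KK$ be an infinite field of characteristic $p>0$, and let $L\geq2n$ be a multiple of $p$. Then
\[
  \tr(\Det_n)\leq\binom{L+2n-1}{2n}^2 .
\]
In particular, if $p\leq4n$, then
\[
  \binom{n}{\lfloor n/2\rfloor}\leq\pr(\Det_n)\leq\tr(\Det_n)\leq(27/4)^{4n}.
\]
\end{thm}

The proof uses the mechanism by which modular invariant rings fail to be Cohen--Macaulay, as in Ellingsrud and Skjelbred \cite{ES}.
We recall the standard facts about group cohomology that are needed; see \cite[Chapters I, V, and VII]{Brown}.

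Let $G$ be cyclic of order $L$ with generator $\sigma$, and let $\nu=1+\sigma+\dotsb+\sigma^{L-1}$.
For a bounded complex $C$ of $G$-modules, $H^*(G,C)$ is the cohomology of the total complex of
\begin{equation}\label{eq:periodic}
  C\xrightarrow{\ \sigma-1\ }C\xrightarrow{\ \nu\ }C\xrightarrow{\ \sigma-1\ }C\xrightarrow{\ \nu\ }\dotsb .
\end{equation}
Quasi-isomorphisms induce isomorphisms on $H^*(G,-)$.
If $C$ is a differential graded algebra on which $G$ acts by automorphisms, the cup product makes $H^*(G,C)$ a ring, naturally in $C$.
Finally, $H^*(G,\ZZ)=\ZZ[\chi]/(L\chi)$, where $\chi$ is represented by the element $1$ in degree two of \eqref{eq:periodic}.
When $p$ divides $L$, the image of $\chi^n$ in $H^{2n}(G,\KK)=\KK$ is therefore nonzero.

\begin{proof}[Proof of Theorem \ref{thm:charp}]
Let $R=\KK[y_a,z_a: a\in\ZZ/L]$, and let $\sigma$ increase all indices by one. For $a,j\in\ZZ/L$ put
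\[
  u_{j,a}=y_az_{a+j},\qquad s_j=\sum_au_{j,a}=\nu(u_{j,0}).
\]

The invariants $s_j$ form a regular sequence. Indeed, they are the coefficients of the product of $y=\sum y_ag^{-a}$ and $z=\sum z_ag^a$ in $\overline{\KK}[g]/(g^L-1)$.
This algebra has finitely many ideals. If $y$ generates the ideal $\mathfrak a$ and $yz=0$, then $(y,z)$ lies in $\mathfrak a\times\operatorname{Ann}(\mathfrak a)$, which has dimension $L$.
So the $L$ forms $s_j$ cut out a set of codimension $L$.

Let $\Lambda$ be the exterior algebra on generators $\eta_j$, $j\in\ZZ/L$, of degree $-1$, with zero differential and trivial action of $G$.
Let $C=R\otimes\Lambda$ be the Koszul complex, with $d\eta_j=s_j$. There are equivariant maps of differential graded algebras
\[
  \overline R=R/(s_j: j\in\ZZ/L)\longleftarrow C\longrightarrow\Lambda .
\]
The left one is a quasi-isomorphism, and the right one sends all $y_a$ and $z_a$ to zero.
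Taking $H^0(G,-)$, we obtain a homomorphism of $\KK$-algebras
\[
  \Phi:\overline R^{\,G}\longrightarrow\bigoplus_{q\geq0}H^q(G,\KK)\otimes\Lambda^q,
\]
where $\Lambda^q$ is the $q$th exterior power.

Now consider
\[
  \Omega_{i,j}=\sum_{0\leq a<b<L}u_{i,a}u_{j,b},\qquad \xi_{i,j}=u_{j,0}\,\eta_i-u_{i,0}\,\eta_j .
\]
Direct calculation gives
\begin{align*}
  (\sigma-1)\Omega_{i,j}&=s_iu_{j,0}-u_{i,0}s_j=d\xi_{i,j},\\
  \nu\,\xi_{i,j}&=s_j\eta_i-s_i\eta_j=-d(\eta_i\eta_j),\\
  (\sigma-1)(\eta_i\eta_j)&=0.
\end{align*}
So $(\Omega_{i,j},\pm\xi_{i,j},\pm\eta_i\eta_j,0,\dotsc)$ is a cocycle of total degree zero in \eqref{eq:periodic}, for signs independent of $i$ and $j$.
This means that $\Omega_{i,j}$ defines an element of $\overline R^{\,G}$, and that
\[
  \Phi(\Omega_{i,j})=\pm\chi\otimes\eta_i\eta_j .
\]
Consequently, for $j_1,\dotsc,j_n\in\{1,\dotsc,n\}$,
\[
  \Phi(\Omega_{1,n+j_1}\dotsm\Omega_{n,n+j_n})=\pm\sgn(j_1,\dotsc,j_n)\;\chi^n\otimes\eta_1\eta_2\dotsm\eta_{2n},
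\]
where the first sign depends only on $n$. The element $\chi^n\otimes\eta_1\dotsm\eta_{2n}$ is nonzero, because $p$ divides $L$ and $L\geq2n$.
Take its coefficient, extend this linear functional from $\overline R^{\,G}$ to $\overline R$, and pull it back to $R$.
After adjusting the sign, we have a linear functional $\ell$ on $R$ such that
\[
  \Det_n=\ell\Bigg(\prod_{i=1}^n\sum_{j=1}^n\Omega_{i,n+j}\,x_{ij}\Bigg),
\]
with $\ell$ applied to each coefficient.

All these coefficients have bidegree $(2n,2n)$ in $(y,z)$. The forms of that bidegree make up a space of dimension $\binom{L+2n-1}{2n}^2$.
Since $\KK$ is infinite, its dual has a basis consisting of evaluations at points of $\KK^{2L}$.
Expand $\ell$ in this basis. Each evaluation contributes one product of $n$ linear forms, the $i$th of which involves only the $i$th row. This proves the first claim.

If $p\leq4n$, we may choose $L\leq4n$. The second claim then follows from $\binom{6n}{2n}\leq(27/4)^{2n}$ and \eqref{eq:lower}.
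\end{proof}

\begin{rem}
The theorem covers the primes with $n<p\leq4n$. For these, $n!$ is invertible, and representations of $S_n$ decompose just as they do in characteristic zero.
So a superexponential lower bound for $\pr(\Det_n)$ over $\CC$, if there is one, needs an argument which fails in all of these characteristics.
\end{rem}

\end{document}
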